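\documentclass[a4paper,1p,10pt]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\CLE}{\mathrm{CLE}_6}

\begin{document}
\begin{frontmatter}
\title{A Razumov--Stroganov correspondence in the bulk:\\
fully-packed loops and two independent critical percolations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Razumov--Stroganov correspondence identifies the boundary link pattern
of fully-packed loops (FPL) of one colour with that of critical bond
percolation. We prove a correspondence for the loops themselves, in the
bulk, and for both colours at once. We consider uniform FPL on a half-plane
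of the square lattice, with a boundary condition that creates $k$ lines of
the 6-Vertex Model at mutual distance at least $k^\eps$, where $\eps>0$ is
arbitrary. We couple them to two independent critical percolations, so that
every macroscopic black or white path lies within $k^{1-\delta}$ of a
percolation interface, and conversely. It follows that the black and the
white loops converge to two independent copies of $\CLE$. The coupling comes
from an exact exchange relation, valid for every density of lines and every
loop weight. The scaling limit at fixed density remains open.
\end{abstract}
\end{frontmatter}

\section{Introduction}

\noindent
A \emph{fully-packed loop} configuration (FPL) colours the edges of the
square lattice in black and white, with two edges of each colour at every
vertex. The \emph{Razumov--Stroganov correspondence}, conjectured in
\cite{RS} and proven by Cantini and Sportiello \cite{CS1}, concerns uniform
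FPL on a square with alternating boundary condition. The black paths pair
the boundary points with the same law as the paths of the \emph{$O(1)$ Dense
Loop Model} on a half-infinite cylinder, which are the interfaces of critical
bond percolation. In \cite{CS2} the same authors refined this by one
parameter, on a large family of domains. These theorems describe the
endpoints of the paths of one colour. They do not say where the paths go, and
they ignore the closed loops. Even at the boundary, a version involving both
colours has been pursued only recently \cite{Sp}.

The correspondence is expected to be the visible part of a larger fact: FPL
should look like percolation everywhere. Coulomb gas arguments \cite{KH,JK}
give the loops of each colour the exponents of percolation hulls. The hulls
converge to the conformal loop ensemble $\CLE$, on the triangular lattice
\cite{Sm,CN} and, by a recent result, on the square lattice \cite{OA}. One is
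thus led to expect that FPL converge to two independent copies of $\CLE$. To
our knowledge, no scaling limit of the bulk loops of FPL has been
established. The recent theorems on the limit shape and on the edge of
Alternating Sign Matrices \cite{BO,Li} concern the height function, whose
scaling limit does not record which edges are connected.

In this paper we prove the expected limit when the lines of the underlying
6-Vertex Model are dilute. Take a half-plane bounded by a lattice diagonal,
and let $k$ lines enter it, at distance $g$ from each other. The odd and the
even steps of these lines fill two arrays of loop-model tiles, which draw the
black and the white paths. Our main result, Theorem \ref{main}, couples the
two arrays with two independent percolations. If $g\ge k^\eps$, all the
macroscopic paths of both colours agree with those of percolation up to an
error $k^{1-\delta}$. Corollary \ref{cle} deduces the convergence to two
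independent $\CLE$. Only this corollary relies on \cite{OA}.

The exponent $\eps$ can be as small as one wishes. In other words, we reach
every scale that is polynomial in the inverse density of the lines. For
$g\ll\sqrt k$ the FPL measure on a $k\times k$ array is far from the product
measure: almost no array of independent tiles encodes an FPL, because almost
all pairs of neighbouring lines would cross. We do not reach a fixed positive
density, and in particular the scaling limit on the $n\times n$ square is not
proven here.

The proof has an exact part and an analytic part. The exact part is a
Yang--Baxter relation with positive weights. It trades one line of the FPL for
one row of black percolation and one row of white percolation, and it
preserves all connections (Theorem \ref{exact}). Applying it $k$ times turns
the FPL into percolation, but each application may displace the loops. The
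analytic part shows that a given piece of a loop is touched by only a
vanishing fraction of the $k$ applications.

Several ideas have earlier sources. The integrable structure behind our
relation is the $U_q(\widehat{sl}_4)$ symmetry of FPL \cite{DN,JZ}; we verify
what we need directly. Peled and Romik \cite{PR} found a rearrangement of two
rows of tiles that preserves connections. Loops were transported by
star--triangle moves in \cite{GM,DKKMO}, with the help of box-crossing
estimates that are not available for FPL. Our coupling is an analogue of the
representation of non-colliding walks in \cite{OY}, built from random
Yang--Baxter moves as in \cite{BP}. The estimates use log-concavity and
monotone resampling in the spirit of \cite{Sh,CH}.

\bigskip\noindent
The paper is organized as follows. Section \ref{s2} describes FPL through
lines and tiles, and identifies the uniform measure. Section \ref{s3} proves
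the exact correspondence and constructs the coupling. Section \ref{s4}
contains the estimates on the lines. Section \ref{s5} states and proves the
correspondence in the bulk, and deduces the scaling limit.

\section{Fully-packed loops}\label{s2}

\noindent
In this section we fix the domain and the measure, and express the paths of
an FPL through the tiles of the Dense Loop Model.

\subsection{Lines and tiles}

\noindent
We draw the lattice diagonally. The vertices are the points $(t,x)$ with
$t\in\{0,1,2,\dots\}$ and $x\in\Z+t/2$, and $(t,x)$ is joined to
$(t+1,x\pm\frac12)$. We call $t$ the time. The edges between times $t$ and
$t+1$ form a vertical zigzag, the \emph{strip} $t$. In the reference
colouring the even strips are black and the odd strips are white, and we name
the strips accordingly. In any other colouring, an edge is \emph{flipped} if
it differs from the reference.

A vertex with $t\ge1$ has two edges of each colour if and only if it has as
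many flipped edges on its left as on its right. This number is its
\emph{occupation}. Fix integers $\nu_1>\dots>\nu_k$, the \emph{sources}. We
require that one flipped edge leaves each $(0,\nu_i)$, and that none leaves
the other vertices at time $0$. The flipped edges of an FPL then form $k$
\emph{lines} $y_1(t)\ge\dots\ge y_k(t)$, with steps $\pm\frac12$, which may
share vertices but not edges. Every such family of lines gives an FPL.

A \emph{state} of size $\ell$ is a sequence $y_1\ge\dots\ge y_\ell$, in $\Z$
or in $\Z+\frac12$, with $y_i>y_{i+2}$. We set $S(y,y')=1$ if $\ell$ lines can
go from $y$ to $y'$ across one strip, and $S(y,y')=0$ otherwise.

The Dense Loop Model has two square tiles. The tile $\uparrow$ joins its left
side to its bottom side, and its right side to its top side. The tile
$\downarrow$ joins left to top, and right to bottom. The \emph{curves} of an
array of tiles are its closed loops and its maximal arcs. When the tiles are
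independent and uniform, these are the interfaces of critical bond
percolation on the square lattice, and we call the array \emph{free}.

The \emph{black array} of an FPL has $k$ rows, numbered from the top. In row
$r$ and column $n$ it has $\uparrow$ or $\downarrow$, according to the step of
$y_r$ in the strip $2n$. The \emph{white array} is defined in the same way
from the strips $2n+1$.

\begin{lemma}\label{tiles}
The black paths of an FPL are the curves of its black array. The horizontal
strands of row $r$ are edges of $y_r$, and the vertical strands between rows
$r$ and $r+1$ are the pieces of black strips between $y_r$ and $y_{r+1}$. The
same holds for white.
\end{lemma}

\begin{proof}
The lines cut a black strip into $k+1$ black pieces, and they are themselves
black in the white strips. Suppose $y_r$ steps up in a black strip. The black
edge arriving from the left continues into the piece below, and the black
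edge leaving to the right continues into the piece above. This is the tile
$\uparrow$, and a down step gives $\downarrow$. If two lines share a vertex,
the piece between them reduces to that vertex. Their two black edges are
joined there, as they are in the array.
\end{proof}

\subsection{The uniform measure on the half-plane}

\noindent
Let $y$ and $z$ be states of sizes $\ell$ and $\ell-1$ in the same lattice,
with $n_x$ and $m_x$ entries equal to $x$. If
$y_1\ge z_1\ge y_2\ge\dots\ge z_{\ell-1}\ge y_\ell$, set
\begin{equation}\label{b}
b(y,z)=\prod_x\Big(\frac23\Big)^{n_xm_x}
\Big(\frac34\Big)^{\binom{n_x}2+\binom{m_x}2},
\end{equation}
and otherwise set $b(y,z)=0$. Define $\psi(\varnothing)=1$ and
$\psi(y)=\sum_zb(y,z)\psi(z)$. Thus $\psi(y)$ is a weighted count of
\emph{patterns}, which are interlacing sequences of states of sizes
$\ell,\dots,1$ that begin with $y$. It is invariant under translation and
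reflection, and
\begin{equation}\label{crude}
9^{-\ell^2}\le\psi(y)\le(y_1-y_\ell+1)^{\ell^2}.
\end{equation}
For the lower bound, delete the last entry at each stage.

\begin{proposition}\label{measure}
As $n\to\infty$, the uniform measure on FPL with sources $\nu$ in the strips
$0,\dots,n-1$, with free right boundary, converges to the law of the Markov
chain started from $\nu$ with transition probabilities
\begin{equation}\label{kernel}
2^{-\ell}\,S(y,y')\,\frac{\psi(y')}{\psi(y)},
\end{equation}
where $\ell=k$ is the size of the state.
\end{proposition}

\noindent
The proof is in Section \ref{coupling}. We call this limit the \emph{uniform
FPL with sources $\nu$}.

\section{The exact correspondence with the Dense Loop Model}\label{s3}

\noindent
In this section the sources are arbitrary. Until Section \ref{coupling}, each
closed loop has an arbitrary weight $\tau$, and $c=\sqrt{\tau+2}$. We write
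$0$ for black and $1$ for white.

\subsection{Threads and the exchange relation}

\noindent
Split every vertex into a left half and a right half, joined by a horizontal
\emph{double edge}. If the occupation is $1$, the double edge carries a black
and a white strand, which continue the two edges of each half. If the
occupation is $0$ or $2$, it carries no strand, and the two edges of each half
are joined to each other. This does not change the paths.

A \emph{thread} is an additional curve, oriented downwards, whose portions
are black or white. It crosses edges by the following rules.
\begin{itemize}
\item \emph{Double edge.} Let $n,m$ be the occupations on the left and on the
right of the crossing, and $\beta,\beta'$ the colours of the thread before
and after it. We require $n+\beta=m+\beta'$. The weight is $c$ if $n\ne m$,
and $1$ otherwise.
\item \emph{Falling edge of a black strip}, from $(t,x)$ to
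$(t+1,x-\frac12)$, crossed from its upper right side. Let $\alpha,\alpha'$ be
the colours of the left and right portions of the edge. We require
$\alpha+\beta=\alpha'+\beta'$. The weight is $c$ if $\alpha\ne\alpha'$, and
$1$ otherwise.
\end{itemize}
At each crossing, the ends of each colour are joined without crossing
strands of that colour. There are two ways when four ends have the same
colour, and one way otherwise. The rules for white strips are obtained by the
reflection $x\mapsto-x$ together with the exchange of colours. This operation
leaves the rule for double edges unchanged.

A \emph{drawing} is a choice of all colours and connections in some region.
We write $\equiv$ between two weighted sums of drawings if they give the same
total weight to every choice of boundary data, black pairing of the ends, and
white pairing of the ends.

In a black strip, take $u=(t,x)$ and $v=(t+1,x+\frac12)$. Let $e$ be the edge
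$uv$, let $e^+$ be the falling edge that ends at $v$, and let $e^-$ be the
falling edge that starts at $u$. A thread can pass from the right of the
strip to its left in two ways:
\begin{itemize}
\item[(a)] it crosses $e^+$, and then the double edge of $u$;
\item[(b)] it crosses the double edge of $v$, and then $e^-$.
\end{itemize}

\begin{lemma}\label{ybe}
The sums over all drawings satisfy $\mathrm{(a)}\equiv\mathrm{(b)}$.
\end{lemma}

\begin{proof}
We introduce an auxiliary crossing on the rising edge $e$, traversed from
below. It obeys the same rule $\alpha+\beta=\alpha'+\beta'$, with other
weights. The weight is $c$ if $\alpha\ne\alpha'$. It is $r=-1-\tau$ if all
four portions have the same colour and the left portion of $e$ is joined to
the outgoing portion of the thread. It is $p=\tau^2+\tau-1$ in the remaining
cases.

Consider the right half of $u$ alone. A thread starts between $e$ and $e^-$,
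and ends between $e^-$ and the double edge. It can either (I) cross $e^-$, or
(II) cross $e$ and then the double edge. We claim that
\begin{equation}\label{half}
\mathrm{(II)}\equiv p\cdot\mathrm{(I)}.
\end{equation}
Call $s$ and $f$ the start and the end of the thread, and $j$ and $o$ the far
ends of $e$ and $e^-$. Let $n$ be the occupation at the far end of the double
edge, and $d$ its black strand when $n=1$. All the rules are invariant under
exchanging the colours and replacing each occupation $n$ by $2-n$, so we may
take $s$ black. Then exactly $n$ of $j,o,f$ are white. There are at most two
white ends in all, so only the black pairing matters. The seven cases are
\[
\begin{array}{cc|cc|c|c}
n&\text{white}&P&Q&\mathrm{(I)}&\mathrm{(II)}\\\hline
0&&(jf)(so)&(js)(fo)&P+Q&pP+(r+c^2\tau)Q\\
1&j&(df)(so)&(ds)(fo)&P+Q&pP+pQ\\
1&o&(dj)(sf)&(df)(sj)&P&pP+(r+r\tau+p+c^2)Q\\
1&f&(dj)(so)&(do)(sj)&cP&cpP+c(r+1+\tau)Q\\
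2&j,o&(sf)&&P&pP\\
2&j,f&(so)&&cP&cpP\\
2&o,f&&(sj)&0&c(r\tau+p+1)Q
\end{array}
\]
For example, take the third row of (II). If the middle portion of the thread
is black, each crossing has two drawings, and the four combinations give
$rQ$, $r\tau Q$, $pP$ and $pQ$. If it is white, we get $c^2Q$. Now
\[
r+c^2\tau=p,\qquad r+r\tau+p+c^2=r+1+\tau=r\tau+p+1=0,
\]
which proves (\ref{half}).

The three kinds of crossing are invariant under a half-turn, so (\ref{half})
also holds at the left half of $v$. Consider the thread that crosses the
double edge of $v$, then $e$, then the double edge of $u$. By (\ref{half}) at
$u$ it is equivalent to $p\cdot\mathrm{(b)}$, and by (\ref{half}) at $v$ to
$p\cdot\mathrm{(a)}$. All weights are polynomials in $c$, so we can cancel
$p$.
\end{proof}

\subsection{From lines to free rows}

\noindent
Consider a vertical thread that crosses all the double edges at one time,
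and is black far above and white far below. Let $\mathbf B(y,z)$ be the sum of
its drawings with the state $y$ on the left and $z$ on the right. At a given
height, its colour is the number of entries of $y$ above that height minus
the number of entries of $z$. So $y$ and $z$ interlace as in (\ref{b}), and
\begin{equation}\label{colour}
\text{the thread is white between $z_i$ and $y_i$, and black between
$y_i$ and $z_{i-1}$.}
\end{equation}
At $\tau=1$, the total weight of a site with occupations $(1,0)$, $(1,1)$,
$(2,1)$, $(2,2)$ is $\sqrt3$, $2$, $\sqrt3$, $1$. Hence the total weight of
$\mathbf B(y,z)$ is $c^{2\ell-1}b(y,z)$.

Let $\mathbf S(y,y')$ be the drawing of a strip. Let $\mathbf S^+(z,z')$ be the
same drawing with one more tile, summed over its two values. The tile is
placed at the top of a black strip, or at the bottom of a white strip, and
the end of the thread of that colour is attached to its left side. Finally,
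let $\boldsymbol\Psi(y)$ be the sum of the drawings of $k$ consecutive
threads, with $y$ on the left and the empty state on the right.

\begin{theorem}\label{exact}
For every $\tau$, and for states of the appropriate sizes,
\begin{equation}\label{one}
\sum_z\mathbf B(y,z)\,\mathbf S^+(z,z')\equiv
\sum_{y'}\mathbf S(y,y')\,\mathbf B(y',z').
\end{equation}
Consequently, if $\mathbf T$ is the sum of all columns of $k$ tiles, of the
colour of the strip,
\begin{equation}\label{all}
\boldsymbol\Psi(y)\,\mathbf T\equiv
\sum_{y'}\mathbf S(y,y')\,\boldsymbol\Psi(y').
\end{equation}
\end{theorem}

\begin{proof}
By symmetry, take a black strip. The extra tile is a crossing of the thread
with a falling edge far above, where everything is black. Push this crossing
down the strip with Lemma \ref{ybe}. Far below, the edge is black and the
thread is white, so the crossing has weight $1$ and changes no connection.
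This gives (\ref{one}). Applying it to each of the $k$ threads gives
(\ref{all}).
\end{proof}

\subsection{The coupling}\label{coupling}

\noindent
From now on $\tau=1$. Taking total weights in (\ref{all}) gives
$S\psi=2^\ell\psi$ on states of size $\ell$, so (\ref{kernel}) is a Markov
kernel.

\begin{proof}[Proof of Proposition \ref{measure}]
Let $Q_n=2^{-kn}S^n1$ and $\kappa=k(k-1)/4$. Set
$\Delta(y)=\prod_{i<j}(y_i-y_j)$ and
$\Delta^+(y)=\prod_{i<j}(y_i-y_j+j-i)$. The probability that $k$ simple
random walks started from $y$ do not meet up to time $n$ is asymptotic to
$C_k\Delta(y)n^{-\kappa}$ \cite{DW}. Lines that never meet are allowed, and
our lines never meet once $y_i$ is replaced by $y_i-i$. So the limit points of
$n^\kappa Q_n(y)/C_k$ lie between $\Delta(y)$ and $\Delta^+(y)$. Since
$Q_n=2^{-kt}S^tQ_{n-t}$, they also lie between $2^{-kt}S^t\Delta(y)$ and
$2^{-kt}S^t\Delta^+(y)$, for every $t$.

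Let $\tilde\psi=\psi\prod_{j<k}j!$. The value of $\psi$ lies between the
numbers of strict and of weak Gelfand--Tsetlin patterns. By Weyl's formula,
$\tilde\psi\le\Delta^+$, and the ratios of $\Delta$, $\tilde\psi$, $\Delta^+$
tend to $1$ as the smallest gap tends to infinity. States with a gap below
$t^{1/4}$ contribute $O(t^{-1/4}(\log t)^{k^2})$ to $2^{-kt}S^t\Delta^+(y)$.
Indeed $Q_t=O(t^{-\kappa})$, and displacements larger than $\sqrt t\log t$ are
negligible. Both bounds therefore tend to
$2^{-kt}S^t\tilde\psi(y)=\tilde\psi(y)$. Hence
$Q_{n-t}(y)/Q_n(\nu)\to\psi(y)/\psi(\nu)$, as required.
\end{proof}

A \emph{move} replaces a drawing of type (a) by a random drawing of type (b).
The new drawing has the same boundary data and the same two pairings, and is
chosen with probability proportional to its weight. By Lemma \ref{ybe}, a move
carries the weights on (a) to the weights on (b).

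At time $0$, choose a drawing of $\boldsymbol\Psi(\nu)$ with probability
proportional to its weight. Number the threads $k,\dots,1$ from left to right,
and let $y^\ell(0)$ be the state on the left of thread $\ell$. Give each thread
an independent uniform tile for each strip. When the threads are at time $t$,
thread $1$ uses its tile to cross the unflipped strip $t$ by moves, as in the
proof of (\ref{one}). This produces the step of $y^1$. Thread $2$ crosses the
resulting strip and produces the step of $y^2$, and so on. This defines
$y^\ell(t)$ for all $\ell\le k$ and $t\ge0$.

\begin{proposition}\label{law}
\begin{itemize}
\item[a)] Given $y^\ell(0),\dots,y^k(0)$, the joint law of the lines
$y^\ell(0),\dots,y^\ell(t)$ and of the pattern $y^\ell(t),\dots,y^1(t)$ is
proportional to the product of their factors $S$ and $b$. In particular,
$y^k$ is the uniform FPL with sources $\nu$.
\item[b)] Given the past of $y^{\ell-1}$, $y^\ell$ and thread $\ell$, the next
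step of $y^{\ell-1}$ has the law (\ref{kernel}), and is independent of the next
tile of thread $\ell$.
\end{itemize}
\end{proposition}

\begin{proof}
The threads $1,\dots,\ell$ evolve autonomously. At each strip their tiles
contribute a constant factor $2^{-\ell}$, and the moves preserve the weights.
This proves a) by induction on $t$. Summing over the patterns shows that each
$y^\ell$ follows (\ref{kernel}). Thread $\ell$ is driven by $y^{\ell-1}$, by
independent randomness, and by its initial drawing. Given $y^{\ell-1}(0)$, that
drawing is independent of the lower threads. This gives b).
\end{proof}

We interpolate between the FPL and percolation by black arrays
$X^k,\dots,X^0$. The top $k-\ell$ rows of $X^\ell$ consist of the black tiles of
the threads $k,\dots,\ell+1$. Its remaining rows form the black array of
$y^\ell$. Then $X^k$ is the black array of the FPL, and $X^0$ is free. The white
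arrays are defined symmetrically, with the tiles of the threads at the
bottom. The two free arrays are independent.

\section{Estimates on the lines}\label{s4}

\noindent
This section shows that the lines do not accumulate, and that $\psi$ varies
slowly where they are far apart. Constants may depend on the exponents and on
the integer $L$ below, but not on $k$ or $\nu$, and $k$ is always large. An
event is \emph{overwhelming} if its complement has probability smaller than
every power of $k$.

\subsection{Monotonicity}

\noindent
An \emph{arrangement} consists of lines $y(0),\dots,y(t)$, followed by a
pattern that begins with $y(t)$. Its weight $W$ is the product of its factors
$S$ and $b$. To compare different sizes and labellings, we let the labels run
over $\Z$. Entries before those in use are $+\infty$, entries after them are
$-\infty$, and a short pattern is completed by empty rows. All labels may be
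shifted by a common integer. Let $\vee$ and $\wedge$ be the entrywise maximum
and minimum.

\begin{lemma}\label{fkg}
For finite sets $\mathcal A,\mathcal B$ of arrangements,
\begin{equation}\label{four}
W(\mathcal A)\,W(\mathcal B)\le
W(\mathcal A\vee\mathcal B)\,W(\mathcal A\wedge\mathcal B).
\end{equation}
The same holds for lines alone, also with extra weights
$\prod_jx_j^{y_j(t)}$.
\end{lemma}

\begin{proof}
By the four functions theorem \cite{AD}, it suffices to treat single
arrangements. For $0\le w\le1$, let $\varphi_w(u,v)$ be $0$ if $u<v$, be $w$
if $u=v$ is finite, and be $1$ otherwise. Then $\varphi_w$ is
log-supermodular. Indeed, if $u<u'$, $v>v'$ and $\varphi_w(u,v)\ne0$, then
$\varphi_w(u',v)=\varphi_w(u,v')=1$.

The weight (\ref{b}) is a product of such functions of two entries. So are
the conditions $y_i>y_{i+2}$ and $|y_i'-y_i|\le\frac12$. The edges of a strip
are totally ordered by height, and disjointness of two lines is the function
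$\varphi_0$ of their edges.
\end{proof}

We use two consequences. By Holley's inequality \cite{Ho}, the lines increase
stochastically when we raise their starting points, their prescribed
endpoints, or a prescribed line below them. Deleting the top lines counts as
raising them to $+\infty$. Moreover, let $\mathbf e_i$ be the $i$-th unit
vector. By (\ref{four}), the ratio $\psi(y+\mathbf e_i)/\psi(y)$ does not
decrease when other entries are raised, or when $y_1,\dots,y_{i-1}$ are
deleted.

\subsection{The lines stay dilute}

\noindent
A state is \emph{$(L,D)$-dilute} if $y_j-y_{j+L}\ge D$ for all $j$. If $y$ is
$(L,D)$-dilute and $b(y,z)>0$, then $z$ is $(L+1,D)$-dilute.

\begin{lemma}\label{dilute}
Let $0<\eps\le1$, $B>0$ and $G=\lfloor k^{\eps/2}\rfloor$. There is $L$ such
that, if $\nu_i-\nu_{i+1}\ge k^\eps$ for all $i$, each state $y^\ell(t)$ is
$(L,G)$-dilute with probability at least $1-k^{-B}$.
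\end{lemma}

\begin{proof}
By Proposition \ref{law}, $y^\ell(t)$ is one row of a random arrangement
started from $\nu$. Let $h(x)$ be the largest label whose entry in this row is
at least $x$. The interval $I=[x,x')$ contains $N(I)=h(x)-h(x')$ entries. Let
$g=\lceil k^\eps\rceil$, and let $\nu^{a}$ be $\nu$ with its labels increased
by $a$. For $0\le s\le g$, the spacing of the sources gives
\begin{equation}\label{chain}
\dots\le\nu^a\le\nu^a+s\le\nu^{a+1}\le\nu^{a+1}+s\le\cdots.
\end{equation}
Comparing $\nu+g$ with $\nu^1$ gives $\EE h(x-g)\le1+\EE h(x)$. So an interval
of length $g$ contains at most one entry on average.

Put $q_m(I)=\PP(N(I)\ge m)$. We claim that, for $I'=I-s$ with an integer
$0\le s\le g$,
\begin{equation}\label{q}
q_{2m}(I)\,\big(1-q_1(I')\big)\le2\,q_m(I)\,q_m(I').
\end{equation}
Let $\mathcal A_a$ be the set of arrangements from $\nu^a$ with $h(x')=0$ and
$h(x)\ge2m$. Let $\mathcal B_{a'}$ be the set of those from $\nu^{a'}+s$ with
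$h(x)=h(x')=m$. A maximum of two such arrangements has $h(x')=m$ and
$h(x)\ge2m$, and a minimum has $h(x')=0$ and $h(x)=m$. By (\ref{chain}), one of
them starts from $\nu^a$ and the other from $\nu^{a'}+s$. Apply (\ref{four})
and sum over $a$ and $a'$, treating $a\le a'$ and $a>a'$ separately. The sum
over the shift removes the condition on the value of $h(x')$, and (\ref{q})
follows.

Let $I$ have length $2G$. Among its disjoint translates inside an interval of
length $g$, some $I'$ has $q_1(I')\le4G/g$. Inequality (\ref{q}) for $I'$ with
$s=0$ gives $q_{2m}(I')\le4q_m(I')^2$. Thus $q_m(I')\le(16G/g)^m$ when $m$ is a
power of $2$, and then $q_{2m}(I)\le4q_1(I)(16G/g)^m$. Sum over
$I=[jG,(j+2)G)$, $j\in\Z$, using $\sum_Iq_1(I)\le2k$. The state fails to be
$(2m,G)$-dilute with probability at most $8k(16G/g)^m$, and we take $m$ large.
\end{proof}

\subsection{Regularity of $\psi$}

\noindent
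We first show that widely spaced lines do not push the top line away quickly.
In this subsection $T=k^{10}$.

\begin{lemma}\label{speed}
Let $0<\eta<\eps'$, $\ell\le k$, and let $d$ be an integer with
$k^{\eps'}\le d\le k$. For the chain (\ref{kernel}) started from
$(-d,-2d,\dots,-\ell d)$, the event that $y_1(t)\le k^\eta t/d$ for all
$t\le T$ is overwhelming.
\end{lemma}

\begin{proof}
Let $R=k^{\eta/4}$ and $\theta=k^{3\eta/4}/d$. Define $K_0=\ell+1$ and
$K_{j+1}=\lceil K_j/R\rceil$, until $K_s=1$. The number $s$ is bounded. Put
$d_j=16^{-j}d$. Decreasing $d$ by a bounded amount only raises the lines, so we
may assume that $d_{s+1}$ is an integer.

Consider at most $2K$ lines, with $K\le k+1$, whose law up to time $T$ has
density at most $k^{CK^2}$ with respect to independent walks with a common
drift. The \emph{deviation} of a line is its distance from the mean of the
corresponding walk. By Hoeffding's inequality, a walk deviates by $D+\theta t$
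at time $t$ with probability at most $2e^{-8D\theta}$. Since
$d_s\theta/R^2$ is of order $k^{\eta/4}$, a union bound shows that the
following event is overwhelming:
\begin{itemize}
\item[$(*)$] at each time $t\le T$, fewer than $K/2R$ lines deviate by
$Kd_s/R+\theta t$ or more; and at time $T$ no line deviates by $\theta T/2$.
\end{itemize}
The chain itself satisfies the density bound, with $K=K_0$ and zero drift, by
(\ref{crude}). So do $2K$ walks with a common drift, started from distinct
points of $[-k^3,0]$ and conditioned to form a family of lines up to time $T$.
Indeed, the Vandermonde determinant stopped at the first meeting is a
martingale, so the walks avoid each other with probability at least
$k^{-CK^2}$.

We prove by induction on $j\ge1$ that the event
\begin{equation}\label{Hj}
y_{K_j}(t)\le-K_jd_j+2j\theta t\qquad\text{for all }t\le T
\end{equation}
is overwhelming. For $j=1$, if it fails, the lines with labels in
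$[K_1/2,K_1]$ violate $(*)$.

Assume (\ref{Hj}), and put $K=K_j\ge2$ and $m=K_{j+1}<K$. Take $2K$
conditioned walks $y'_i$ as above, started from $-id_j/4$, with drift
$(2j+1)\theta$. On $(*)$, the line $y'_K$ stays strictly above the right side
of (\ref{Hj}). Otherwise the lines $y'_K,\dots,y'_{2K}$ would all deviate by
$Kd_j/2+\theta t$. Also on $(*)$, every $y'_i$ ends above every $y_i$.

Condition on the $K$-th lines and on the endpoints. In both systems the first
$K-1$ lines are then uniform, and their boundary data are ordered. So it
suffices to prove the next case of (\ref{Hj}) for $y'_m$. If
$y'_m(t)>-md_{j+1}+(2j+2)\theta t$, the lines with labels in $[m/2,m]$ deviate
by $md_{j+1}+\theta t$, which contradicts $(*)$. The case $j=s$ is the lemma.
\end{proof}

\begin{proposition}\label{harnack}
Fix $L$ and $\eps',\eta>0$. Let $y$ be an $(L,D)$-dilute state of size
$\ell\le k$, with $k^{\eps'}\le D\le k$, such that $y+\mathbf e_i$ is a state.
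Then $\psi(y+\mathbf e_i)\le C\psi(y)$. If moreover $y_i-y_{i+1}\ge D$, or
$i=\ell$, then
\[
\psi(y+\mathbf e_i)\le(1+k^\eta/D)\,\psi(y).
\]
The reflected statements hold for $y-\mathbf e_i$.
\end{proposition}

\begin{proof}
We may assume $\eta<\eps'$. By monotonicity of the ratio, we may also assume
that $i=1$ and that all gaps are at most $k$. Let $m$ be the first index with
$y_m-y_{m+1}\ge D/L$, or $m=\ell$ if there is none. Then $m\le L$, and $m=1$ in
the second assertion. With $d=\lfloor D/4L^2\rfloor$ we have
$y_{m+j}\le y_m-2d-jd$ for $j\ge1$. Put $v=k^{\eta/2}/d$.

Run the chain from $y+\mathbf e_1$ up to time $T$. The event
\[
E:\quad y_{m+1}(t)\le y_m-2d+vt\ \ (t\le T),\qquad
y_j(T)\le y_j+vT\ \ (j\le m)
\]
is overwhelming. For the first part, delete the top $m$ lines, raise the
others and use Lemma \ref{speed}. For the second, use (\ref{crude}) and
Hoeffding's inequality.

Given the lower lines and the endpoints, let $Z(u)$ be the number of ways to
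draw the top $m$ lines from the top $m$ entries of $u$. As
$S^T\psi=2^{\ell T}\psi$,
\begin{equation}\label{ratio}
\frac{\psi(y)}{\psi(y+\mathbf e_1)}\ge
\EE\Big[\mathbf 1_E\,\frac{Z(y)}{Z(y+\mathbf e_1)}\Big].
\end{equation}
Let $Z^*(u)$ count the families of $m$ lines from the same points that stay
above $y_m-d+vt$ and whose $j$-th line ends above $y_j+vT$. We weight them by
$\prod_jx_j^{y_j(T)}$, with $x_j>1$. On $E$, inequality (\ref{four}) gives
\[
Z(y+\mathbf e_1)\,Z^*(y)\le Z^*(y+\mathbf e_1)\,Z(y).
\]
Dropping the constraints in the numerator, we get
$Z^*(y+\mathbf e_1)/Z^*(y)\le x_1/P$. Here $P$ is the probability that
independent walks from $y_1,\dots,y_m$, with drifts $(x_j-1)/(2x_j+2)$, satisfy
the constraints of $Z^*$.

If $m=1$, choose the drift $2v$. Then $x_1=1+O(v)$, and the constraints are
overwhelming because $dv=k^{\eta/2}$. So (\ref{ratio}) gives the second
assertion. In general, choose fixed, strictly decreasing, positive drifts.
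With probability bounded below, the walks separate in a bounded number of
steps and never meet again. So $P$ is bounded below, which gives the first
assertion.
\end{proof}

\begin{corollary}\label{offset}
Fix $L$ and $\eps',\eta>0$. Let $y$ be $(L,D)$-dilute, of size at most $k$,
with $k^{\eps'}\le D\le k$ and $y_i-y_{i+1}\ge D$. Let $z$ have the law
$b(y,z)\psi(z)/\psi(y)$. Given the entries $z_j$ with $j\ne i$, and for
$w\ge1$, the entry $z_i$ is within $w$ of $y_i$ or $y_{i+1}$ with probability
at most $wk^\eta/D$.
\end{corollary}

\begin{proof}
We may assume $w\le D/4$. The conditional law of $z_i$ on $[y_{i+1},y_i]$ is
proportional to $\psi(z)$, except for a factor at most $1$ at each endpoint.
On $[y_i-D/2,y_i]$ we have $z_i-z_{i+1}\ge D/2$. By Proposition \ref{harnack},
lowering $z_i$ by one in this range divides its probability by at most
$1+2k^{\eta/2}/D$. So each value within $D/4$ of $y_i$ has probability
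$O(k^{\eta/2}/D)$. The other end is symmetric.
\end{proof}

\section{The Razumov--Stroganov correspondence in the bulk}\label{s5}

\noindent
We now show that the coupling of Section \ref{coupling} barely moves the
macroscopic curves.

\subsection{The correspondence for curves}

\noindent
Tiles have side $1$. The distance between two curves is their uniform
distance, minimized over parametrizations.

\begin{theorem}\label{main}
For all $\eps,A>0$ there is $\delta>0$ with the following property. Let $k$ be
large, and let $\nu_i-\nu_{i+1}\ge k^\eps$ for all $i$. The uniform FPL with
sources $\nu$ can be coupled with two independent free arrays of $k$ rows, one
for each colour, so that the following holds with probability at least
$1-k^{-A}$. For each colour, there is a one-to-one partial matching between
the curves of the FPL array and those of the free array, such that
\begin{itemize}
\item[a)] matched curves are at distance at most $k^{1-\delta}$;
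\item[b)] every curve of either array that has diameter at least
$k^{1-\delta}$, and lies between the columns $k^{1-\delta}$ and $k^A$, is
matched.
\end{itemize}
\end{theorem}

\noindent
We may assume $\eps\le1\le A$. We treat the black arrays. For the white ones,
reflect and exchange the colours. Put $N=\lceil4k^A\rceil$. By Lemma
\ref{dilute}, there is $L$ such that, with probability at least $1-k^{-A-2}$,
\begin{equation}\label{good}
\text{all the states $y^\ell(t)$ with $t\le2N$ are $(L,G)$-dilute.}
\end{equation}

Fix $\ell$, and write $y=y^\ell$ and $z=y^{\ell-1}$. The arrays $X^\ell$ and
$X^{\ell-1}$ can differ only in their last $\ell$ rows, which we number
$1,\dots,\ell$. Row $i$ is drawn by $y_i$ in $X^\ell$, and by $z_{i-1}$ in
$X^{\ell-1}$. Here $z_0$ stands for the tiles of thread $\ell$. We give each row
a \emph{cell} $(i,t)$ for every strip $t$. In a white strip, the cell holds a
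horizontal black strand.

The \emph{boundary} $i$, between rows $i$ and $i+1$, has \emph{offset}
$y_i(t)-z_i(t)$. An offset changes by at most $1$ across a strip. The boundary
is \emph{active} at time $t$ if its offset is at most $1$. The boundaries $0$
and $\ell$ are never active. When boundary $i$ is active at time $t$, we link
the four cells in the rows $i,i+1$ and the strips $t-1,t$. The connected
components of cells are the \emph{clusters} of thread $\ell$.

The proof of Theorem \ref{main} splits into three lemmas.

\begin{lemma}\label{local}
On a finite cluster that does not meet the strip $0$, the arrays $X^\ell$ and
$X^{\ell-1}$ induce the same pairing of the strands entering the cluster. In
particular, they agree on a cluster made of one cell.
\end{lemma}

\begin{lemma}\label{short}
With probability at least $1-k^{-A-1}$, every cluster of every thread that
meets the first $N$ strips has diameter at most $2\log^2k$.
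\end{lemma}

\begin{lemma}\label{rare}
There are $\gamma>0$ and $L_1$ such that the following holds with probability
at least $1-k^{-A-1}$, where $M=\lfloor k^\gamma\rfloor$. Take any $t\le N$, any
interval $J$ of at most $10M$ labels, and any $M$ consecutive threads. At most
$L_1$ of these threads have, at time $t$, an offset at most $10M$ with label in
$J$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{local}]
Suppose boundary $i$ is inactive at time $t$, and choose $x$ with
$z_i(t)<x<y_i(t)$. Consider the moment when the crossing that travels along
strip $t$ sits on an edge leaving $(t,x)$. That edge is not flipped, and the
thread is white by (\ref{colour}). In a black strip, the crossing therefore
contains a single black strand. It is the vertical strand between rows $i$ and
$i+1$ in both arrays. In a white strip, the crossing contains no black strand.
The moves made between two consecutive such places concern one group of
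vertically linked cells, and they preserve the black pairing of its ends.

Next, suppose that neither boundary of row $i$ is active at time $t$. By
(\ref{colour}), the thread then simply carries a black strand from $y_i$ to
$z_{i-1}$. Note also that an equality $y_i=y_{i+1}$ or $z_{i-1}=z_i$ makes
boundary $i$ active, so doubly occupied vertices lie inside clusters.

Let $\Pi_t$ be the drawing made of the strips of $y$ before time $t$, the thread
at time $t$, and the strips of $z$ after time $t$. Restrict it to the cluster.
By Lemma \ref{tiles}, its pairing is that of $X^{\ell-1}$ when $t$ is the left
end of the cluster, and that of $X^\ell$ when $t$ is the right end. By the first
paragraph, the pairing is unchanged from $\Pi_t$ to $\Pi_{t+1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{short}]
Put $w=\lceil\log^2k\rceil$. In an $(L,G)$-dilute state, one of any $L$
consecutive gaps is at least $G/L$. Apply Corollary \ref{offset} to a bounded
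but large number of such gaps. We obtain a constant $L_2$ such that, on
(\ref{good}) and outside an event of probability $k^{-A-2}$, the following
holds for all $\ell$ and all $t\le N$: no $L_2-1$ consecutive offsets are all
at most $w+2$.

Take a cluster, and a cell $(i,t)$ of it with $t$ minimal. There are
boundaries $i_0<i\le i_1$, with $i_1-i_0\le L_2$, that stay inactive during
$[t,t+w]$. It suffices to find a time in $(t,t+w]$ at which all the boundaries
between $i_0$ and $i_1$ are inactive. The cluster can then leave this band of
rows neither vertically nor to the right.

During $[t,t+w]$, the lines $z_{i_0},\dots,z_{i_1-1}$ stay at distance at least
$2$ from the other lines of $z$. By Propositions \ref{law} and \ref{harnack},
as long as $z$ is dilute, each allowed joint step of this group has
conditional probability bounded below. Indeed, fix the steps of the other
lines. Two possible outcomes are reached from their minimum by a bounded
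number of unit raises, made from top to bottom.

We now exhibit a bounded sequence of steps that deactivates the band. We use
the following observation.

\smallskip\noindent
\emph{Suppose that boundary $j-1$ is inactive at the start of a black strip,
and that $z_{j-1}$ steps up to a singly occupied vertex. Then $y_j$ steps up.}

\smallskip\noindent
Indeed, before the moves, the vertical strand at boundary $j-1$ is joined to
the right end of $z_{j-1}$. If $y_j$ stepped down, it would be alone at its
starting vertex, and this strand would be joined to its left end. But the
moves preserve the pairing. The same applies to $j=1$ when the tile of the
thread is $\uparrow$.

First, for $L_2$ strips, let each line of the group step up, unless it shares
its vertex with the line above. The lines separate one after the other, from
the top. Then, for $a=i_0+1,\dots,i_1-1$ in turn, prescribe four strips. In the
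white strips all the lines of the group step down, so no offset of the band
decreases. In the black strips $z_j$ steps up for $j<a$, and down for $j\ge a$.
These steps keep the lines apart. The boundaries $i_0,\dots,a-1$ are already
inactive, so the observation makes $y_j$ step up in the black strips for
$i_0<j\le a$. The offsets above $a$ do not decrease, and the offset at $a$
gains at least $2$. At the end the whole band is inactive.

This sequence has length at most $5L_2$, and conditional probability bounded
below. The probability that (\ref{good}) holds and that the sequence is not
seen within $w$ strips is at most $e^{-w/C}$. A union bound over $\ell$, $i$ and
$t$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{rare}]
Put $\beta=\eps/8L$, $\gamma=\eta=\beta/8$ and $H_s=\frac12k^{\eps/2-s\beta}$.
Note that $H_0\le G$ and $H_L>10M$. Fix $t$ and $J$. By Proposition \ref{law},
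the states $y^k(t),\dots,y^1(t)$ form a Markov chain, with the kernel of
Corollary \ref{offset}. Condition on the chain down to $y^\ell$, and assume that
$y^\ell$ is $(L,G)$-dilute. The next $L$ states are then $(2L,G)$-dilute. For
$0\le s<L$, let $E_s$ be the event that
\[
y^{\ell-s}_j-y^{\ell-s}_{j+L-s}\ge H_s
\]
for all $j\in J$ for which both entries exist. The event $E_0$ holds.

Assume $E_s$, with $n=L-s\ge2$, and write $y,z$ for $y^{\ell-s},y^{\ell-s-1}$.
For $j\in J$, one of
\[
y_j-y_{j+1},\qquad y_{j+1}-y_{j+n-1},\qquad y_{j+n-1}-y_{j+n}
\]
is at least $H_s/3$. On the other hand,
\[
z_j-z_{j+n-1}=(z_j-y_{j+1})+(y_{j+1}-y_{j+n-1})+(y_{j+n-1}-z_{j+n-1}).
\]
By Corollary \ref{offset}, $E_{s+1}$ therefore fails with conditional
probability $O(Mk^{\eta-\beta})$. On $E_{L-1}$, all the gaps with label in $J$
are at least $H_{L-1}$. One more application shows that the offsets of thread
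$\ell-L+1$ with label in $J$ exceed $H_L$, except with a probability of the
same order.

Call a thread bad if it has an offset at most $10M$ with label in $J$. We have
shown that thread $\ell-L+1$ is bad with conditional probability at most
$k^{-\beta/2}$. Whether it is bad is decided by the chain down to
$y^{\ell-L}$. Now take $M$ consecutive threads, discard the first $L$, and split
the others into residue classes modulo $L$. The probability that (\ref{good})
holds and that a given class has $m$ bad threads is at most
$(Mk^{-\beta/2})^m\le k^{-\beta m/4}$. For $m$ large we can sum over all $t$,
$J$ and ranges of threads, and take $L_1=L(m+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume the events of Lemmas \ref{short} and \ref{rare}. A \emph{trace} is a
sequence of points $p_\ell$, for consecutive values of $\ell$, such that $p_\ell$
and $p_{\ell-1}$ either coincide or lie in the same cluster of thread $\ell$,
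with more than one cell.

Follow a trace through $M$ consecutive threads, starting in some row and
strip $t$. The label of this row shifts by one from each thread to the next.
As long as the trace is within $M$ of its starting point, only the boundaries
with labels in a fixed interval $J$ of length $10M$ can affect it. If one of
them is active near the trace, its offset at time $t$ is at most $10M$. By
Lemma \ref{rare}, this happens for at most $L_1$ threads. By Lemma \ref{short},
the trace moves by at most $2L_1\log^2k$, which is less than $M$. So a trace
that starts in the first $k^A$ columns moves in total by at most
\[
\Delta_0=2L_1(k/M+1)\log^2k.
\]
Choose $\delta>0$ such that $4\Delta_0\le k^{1-\delta}$ for large $k$.

Consider a curve of $X^\ell$ that is not contained in one cluster, and that
meets only finite clusters disjoint from the strip $0$. By Lemma \ref{local}, it
corresponds to a unique curve of $X^{\ell-1}$ that visits the same clusters in
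the same order, and conversely. The two curves can be parametrized so that
corresponding points coincide, or lie in the same cluster with more than one
cell.

Start from a curve of $X^k$ as in b), and apply these correspondences for
$\ell=k,k-1,\dots$. Corresponding points form traces, so each curve obtained
is within $\Delta_0$ of the original. It therefore has diameter at least
$2\Delta_0$, and stays at distance at least $3\Delta_0$ from the strip $0$. So
the procedure continues down to $X^0$. The same argument applies from $X^0$
upwards. Each step is one-to-one, and we obtain the required matching. The
failure probabilities for the two colours add up to less than $k^{-A}$.
\end{proof}

\subsection{Convergence to two independent $\CLE$}

\noindent
We use the case $q=1$ of the theorem of \cite{OA}. As the mesh tends to zero,
the collection of all interface loops of critical bond percolation on the
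square lattice converges in law to the whole-plane nested $\CLE$. The topology
is that of matchings: two collections are close when their loops of
non-negligible spherical diameter can be matched one-to-one at small uniform
distance.

\begin{corollary}\label{cle}
Let $\eps>0$, and let $g=g(k)\ge k^\eps$ be an integer. Take the uniform FPL
with sources $\nu_i=-ig$, $1\le i\le k$, and rescale it by
$(t,x)\mapsto(t/2k,\,x/gk)$. As $k\to\infty$, its black and white loops converge
jointly, in $U=(0,\infty)\times(-1,0)$, to two independent whole-plane $\CLE$.

More precisely, there are couplings with the following property. For every
compact $Q\subset U$ and every $a>0$, with probability tending to $1$, the loops
of each colour admit a one-to-one partial matching with those of the
corresponding $\CLE$. Matched loops are within distance $a$, and all loops in
$Q$ of diameter larger than $a$, on either side, are matched.
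\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $A=2$. Extend the two free arrays to independent
percolations of the plane, and couple these with two independent $\CLE$ by
\cite{OA}. This proves the statement for the two arrays, with the tile in row
$r$ and column $n$ placed at $(n/k,-r/k)$.

It remains to return to the lattice. For $t=O(k)$ we have $y_r(t)=-rg+O(k)$, so
$y_r(t)/gk=-r/k+O(1/g)$. By Lemma \ref{tiles}, each rescaled loop of the FPL in a
bounded region is thus within $O(1/g+1/k)$ of the corresponding loop of its
array.
\end{proof}

By Proposition \ref{measure}, the theorem and the corollary also hold for the
uniform measure on a sufficiently long finite strip with free right boundary.

At a fixed density of lines, Theorem \ref{exact} and the coupling remain
exact. However, a positive fraction of the threads should then act on each
piece of a loop, and we expect a macroscopic displacement. Proving that this
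displacement is deterministic would extend the correspondence in the bulk to
that regime.

\end{document}
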